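\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\bt}{\mathbf t}
\newcommand{\kg}{\mathfrak g}
\newcommand{\kv}{\mathfrak v}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sL}{\mathsf L}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\SL}{SL}
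\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\dev}{dev}

\title[Effective equidistribution of self-affine measures]{A two-sided criterion for effective equidistribution of self-affine measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when a translate of a self-affine measure, placed on a unipotent orbit in $\SL_{d+1}(\R)/\SL_{d+1}(\Z)$, is effectively equidistributed. For every self-affine measure, every translating element and every base point, the distance to Haar measure lies between two negative powers of an explicit height. The height depends on the measure only through the convex hull of its support. This extends a theorem of H.~Zhang on products of self-similar measures and diagonal elements of the open expanding cone.

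The proof compares nearby cylinders of the fractal inside a counterexample of nearly minimal size. It uses no projection theorem.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix $d\ge2$ and put $n=d+1$. A probability measure $\sigma$ on a Euclidean space is \emph{self-affine} if $\sigma=\sum_i\lambda_i(\phi_i)_*\sigma$ for finitely many weights $\lambda_i>0$ and affine maps $\phi_i$ whose linear parts $M_i$ are invertible and satisfy $\|M_i\|<1$. We write $K$ for the support, and call $\sigma$ \emph{non-degenerate} if no affine hyperplane contains $K$. No separation condition is imposed. Examples are self-similar measures with arbitrary rotations, Bernoulli measures on Bedford--McMullen carpets, and Lebesgue measure on a parallelepiped of any dimension. Products of self-affine measures are self-affine.

Let $G=\SL_n(\R)$, $\Gamma=\SL_n(\Z)$, and let $X=G/\Gamma$ have Haar probability measure $m_X$. We give $G$ a right-invariant Riemannian metric and $X$ the quotient metric. For $s\in\R^d$ and $\bt\in\R_{>0}^d$ set
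\[
u(s)=\begin{pmatrix}I_d&s\\0&1\end{pmatrix},\qquad
a(\bt)=\operatorname{diag}\bigl(t_1^{1/n},\dots,t_d^{1/n},(t_1\cdots t_d)^{-1/n}\bigr).
\]
For $\sigma$ on $\R^d$, $g\in G$ and $x\in X$, the \emph{discrepancy} is
\[
\cD_\sigma(g,x)=\sup_{\|f\|_{\rm Lip}\le1}\Bigl|\int f(gu(s)x)\dd\sigma(s)-m_X(f)\Bigr|,
\]
where $\|f\|_{\rm Lip}$ is the sum of the supremum norm and the Lipschitz constant.

H.~Zhang \cite[Theorem 1.3]{Zha} proved that if $\sigma$ is a product of $d$ non-atomic self-similar measures on $\R$, then
\begin{equation}\label{eq:zhang}
\cD_\sigma(a(\bt),x)\ll\inj(x)^{-1}(\min_it_i)^{-c}\qquad(\bt\in\R^d_{>1},\ x\in X).
\end{equation}
(He uses a $C^l$ norm, which by smoothing only affects $c$.) We remove the restrictions on both the measure and the translating element. Equidistribution can then fail, and the following quantity accounts for every failure.

\begin{defn}
Let $\cV$ be the set of nonzero elements of the lattices $\bigwedge^j\Z^n$ ($1\le j\le d$) and $\mathfrak{sl}_n(\Z)$, where $G$ acts on $\kg=\mathfrak{sl}_n(\R)$ by conjugation. For $x=h\Gamma$ put $\cV(x)=h\cV$. The \emph{height} of $(g,x)$ is
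\[
H(g,x)=\min_{v\in\cV(x)}\ \max_{s\in\conv K}\|gu(s)v\|.
\]
\end{defn}

\begin{thm}\label{thm:main}
Let $\sigma$ be any self-affine measure on $\R^d$. There are $C,c>0$, depending only on $\sigma$, such that for all $g\in G$ and $x\in X$,
\[
C^{-1}\bigl(1+H(g,x)\bigr)^{-C}\le\cD_\sigma(g,x)\le C\bigl(1+H(g,x)\bigr)^{-c}.
\]
\end{thm}

So a sequence of translates equidistributes exactly when its height tends to infinity, and the rate is determined up to the value of the exponent. We do not determine the best exponent.

Call $x$ \emph{Diophantine} if for some $\tau>0$ all Pl\"ucker coordinates, respectively all off-diagonal entries, of every $v\in\cV(x)$ have modulus at least $(2+\|v\|)^{-\tau}$. By the Borel--Cantelli lemma almost every $x$ is Diophantine.

\begin{cor}\label{cor:cone}
Let $\sigma$ be a self-affine measure on $\R^d$.
\begin{enumerate}
\item The estimate \eqref{eq:zhang} holds if and only if $\sigma$ is non-degenerate.
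\item If $\sigma$ is non-degenerate and $x$ is Diophantine, there is $c>0$ such that $\cD_\sigma(a(\bt),x)\ll_x(\max_it_i)^{-c}$ on the closed cone $\bt\in\R^d_{\ge1}$.
\end{enumerate}
\end{cor}

Part (2) includes the walls of the cone and has the largest coordinate in place of the smallest. The next consequence says that the fractal structure never creates an obstruction of its own.

\begin{cor}\label{cor:hull}
If the supports of two self-affine measures $\sigma,\sigma'$ on $\R^d$ have the same affine hull, then $\cD_\sigma\ll\cD_{\sigma'}^{\,c}$ on $G\times X$ for some $c>0$. In particular, a sequence of translates of $\sigma$ equidistributes if and only if the same translates of Lebesgue measure on a cube in the affine hull do.
\end{cor}

For Lebesgue measure on $\R^d$, effective equidistribution in the cone is due to Kleinbock and Margulis \cite{KM96,KM12}. For self-similar measures and equal weights it was obtained by Khalil and Luethi \cite{KL} under rationality and dimension hypotheses, and by B\'enard, He and Zhang \cite{BHZ1,BHZ2} in general. Shao \cite{Shao} treats smooth images of these measures. Khalil, Luethi and Weiss \cite{KLW} proved a qualitative theorem for rational carpets along non-divergent diagonal sequences. Aggarwal and Gorodnik \cite{AG} gave a rate in closed subcones for products with a common contraction ratio, and \cite{Zha} reached the open cone for all products.

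For smooth measures in proper affine subspaces and equal weights, qualitative criteria were found by Kleinbock, de Saxc\'e, Shah and Yang \cite{KSSY} and by Shah and Yang \cite{SY}. Our height is a quantitative counterpart of their obstructions, and Corollary \ref{cor:hull} carries their criteria over to self-affine measures. When $d=2$ and $\sigma$ is Lebesgue measure on a segment, effective results are due to L.~Yang \cite{Yang}; see also \cite{LMWY,Xing}.

\medskip
\noindent\textbf{On the proof of Theorem \ref{thm:main}.}
As in \cite{Ven,LM,BHZ2}, mixing reduces the upper bound to showing that a translate gives little mass to any set of less than full dimension at a small scale $\delta$. Suppose this fails. We choose an offending set whose size is minimal up to a small power of $\delta$, which plays the role of a minimal set in topological dynamics. A counting argument then finds two cylinders of the fractal that differ by a non-constant polynomial of moderate size. By minimality the offending set is weakly invariant under the values of this polynomial. Products of these values nearly fill a unipotent group, so the offending set contains a large part of a long unipotent orbit.

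To exclude this we repeat the argument, enlarging the unipotent group one dimension at a time until it is horospherical. The comparison of nearby orbits comes from Ratner \cite{Rat} and Margulis--Tomanov \cite{MT}, and the volume count in Section \ref{sec:unip} is a finitary form of their entropy argument. Giving two pasts a common future is an idea of Benoist and Quint \cite{BQ}.

\medskip
\noindent\textbf{Structure of the paper.}
Section \ref{sec:prelim} collects preliminaries and Section \ref{sec:height} studies heights. Section \ref{sec:proof} proves the results above from two auxiliary statements. These are established in Section \ref{sec:unip} and Appendix \ref{sec:flat}.

\medskip
\noindent\textbf{Notations.}
$B_r$ is the ball of radius $r$ about $1\in G$. The constants $c,C>0$ may change from line to line, and $a\asymp b$ means $a\ll b\ll a$. In arguments with a scale $\delta$, the scale is small in terms of all chosen constants. Multiplicative implied constants may depend on these choices. Unlabelled constants in exponents, as in $e^{cq}$ or $e^{O(q)}$, do not.

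\section{Preliminaries}\label{sec:prelim}

\subsection{Polynomials on self-affine sets}
From now on, unless stated otherwise, $\sigma$ is a non-degenerate self-affine measure on $\R^m$, where $m\ge1$ is unrelated to $d$, and $0\in K$. Let $\Omega$ be the space of infinite words with its Bernoulli measure $\PP$. The coding map $\omega\mapsto s(\omega)$ sends $\PP$ to $\sigma$, and $\omega|_j$ is the prefix of length $j$. For a finite word $w=i_1\cdots i_j$ put $\phi_w=\phi_{i_1}\circ\dots\circ\phi_{i_j}$, with linear part $M_w$, and $K_w=\phi_w(K)$. For a vector-valued polynomial $P$ put
\[
P_w=P\circ\phi_w,\qquad\|P\|_K=\max_K\|P\|,\qquad\osc P=\operatorname{diam}P(K).
\]

\begin{lemma}\label{lem:poly}
The following hold uniformly for polynomials of degree at most $D$.
\begin{enumerate}
\item $\|P_w\|_K\ge e^{-C|w|}\|P\|_K$ and $\osc P_w\ll e^{-c|w|}\osc P$.
\item $\sigma\{s:\|P(s)\|<\eps\|P\|_K\}\ll\eps^c$.
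\item If $P,Q$ are scalar and $\|PQ-1\|_K\le\eps\le\frac12$, then $\osc P\ll\eps^c\|P\|_K$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $P$ is scalar. Let $\mathcal P$ be the space of restrictions to $K$ of polynomials of degree at most $D$. Since $\phi_i(K)\subset K$, the map $P\mapsto P\circ\phi_i$ is well defined on $\mathcal P$. It is onto because $\phi_i$ is invertible, so it is bijective. Also, by finite dimensionality, each $P\in\mathcal P$ is $O(\osc P)$-Lipschitz on $K$. This gives (1).

By (1) there is $q$ such that every $w$ has an extension $wv$, $|v|=q$, with $|P|\ge\frac12\|P_w\|_K$ on $K_{wv}$. Hence $|P|<\frac12e^{-Cjq}\|P\|_K$ with probability at most $(1-\min_i\lambda_i^q)^j$. This gives (2).

It follows from (2) that $\|P\|_K\|Q\|_K\ll\|PQ\|_K$ for all $P,Q$. For (3), let $s_0\in K$ be the fixed point of $\phi_1$ and normalise $P(s_0)=1$, so that $|Q(s_0)|\ge\frac12$. Put $P'=P\circ\phi_1^{-j}$ and $Q'=Q\circ\phi_1^{-j}$ with $j=\lfloor c|\log\eps|\rfloor$. By (1), $\|P'Q'-1\|_K\le1$. As $\|Q'\|_K\ge\frac12$, we get $\|P'\|_K\ll1$, and (1) gives $\osc P\ll e^{-cj}$.
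\end{proof}

\begin{lemma}\label{lem:veronese}
There is a polynomial map $\nu:\R^m\to\R^{m'}$ such that $\nu_*\sigma$ is self-affine and non-degenerate, and every polynomial of degree at most $3$ vanishing at $0$ agrees on $K$ with a linear form in $\nu$.
\end{lemma}

\begin{proof}
Take $D=3$ and let the coordinates of $\nu$ form a basis of $\{P\in\mathcal P:P(0)=0\}$. On $K$ we have $\nu\circ\phi_w=\tilde\phi_w\circ\nu$ with $\tilde\phi_w$ affine and invertible. By Lemma \ref{lem:poly}(1), the maps $\tilde\phi_w$ with $|w|$ fixed and large are contractions.
\end{proof}

\subsection{Non-divergence, mixing and the \L ojasiewicz inequality}

\begin{prop}\label{prop:km}
Let $h:\R^m\to\SL_k(\R)$ be polynomial of bounded degree. Suppose $\|hY\|_K\ge1$ for all nonzero decomposable $Y\in\bigwedge^j\Z^k$, $0<j<k$. Then $h(s)\Z^k$ has a nonzero vector shorter than $\eps$ with $\sigma$-probability $O(\eps^c)$.
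\end{prop}

\begin{proof}
This is the estimate of Kleinbock and Margulis \cite{KM98} in the form \cite[Theorem 2.2]{Kle}. That form applies to a doubling measure on a Besicovitch metric space, provided the functions $\|hY\|$ satisfy the inequality of Lemma \ref{lem:poly}(2) on every ball. We use it on the ultrametric space $(\Omega,\PP)$, whose balls are cylinders. The required inequality is Lemma \ref{lem:poly}(2) for $(hY)_w$.
\end{proof}

Recall that $\inj(x)$, the length of a shortest vector of $x$, and $\max\{\|g\|^{-1}:x=g\Gamma\}$ are bounded by powers of one another. We use mixing in the form
\begin{equation}\label{eq:mix}
\Bigl|\int f(gx)f'(x)\dd m_X-m_X(f)m_X(f')\Bigr|\ll\|g\|^{-c}\|f\|_{\rm Lip}\|f'\|_{\rm Lip},
\end{equation}
which follows from \cite[Corollary 2.4.4]{KM96} by smoothing. Finally, a real polynomial $f$ with nonempty zero set $\mathcal Z$ satisfies the global \L ojasiewicz inequality \cite{Hor}
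\begin{equation}\label{eq:loj}
\dist(x,\mathcal Z)\ll|f(x)|^c(1+\|x\|)^C.
\end{equation}

\section{Heights}\label{sec:height}

\subsection{Avoidance}
Every irreducible algebraic representation $W$ of $G$ is defined over $\Q$, and there are finitely many in each dimension. Fix in each a $\Gamma$-invariant lattice $W_\Z$ and a Euclidean norm, the standard ones for $\bigwedge^j\R^n$. For a polynomial map $\Phi:\R^m\to G$ and $l\ge2^n$ put
\[
\Delta_l(\Phi)=\min\{\|\Phi v\|_K:\ v\in W_\Z\setminus\{0\},\ 2\le\dim W\le l\}.
\]
For nilpotent $N\in\kg$ and $y=g\Gamma$, let $\Delta_l(N,y)$ be this quantity for the map $r\mapsto\exp(rN)g$ and Lebesgue measure on $[0,1]$. If $\Phi$ has bounded degree and $\Delta_l(\Phi)\ge1$, Proposition \ref{prop:km} gives
\begin{equation}\label{eq:nondiv}
\sigma\{s:\inj(\Phi(s)\Gamma)<\eps\}\ll\eps^c.
\end{equation}
The next lemma is an avoidance principle in the spirit of \cite{LMMS}.

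\begin{lemma}\label{lem:avoid}
Fix $D,k,l_0$ and a nontrivial irreducible $W$. There are $l$ and $\kappa>0$ with the following property. Let $\Phi$ have degree at most $D$ and $\Delta_l(\Phi)\ge R\ge1$, and let $s,s_1,\dots,s_k$ be independent with law $\sigma$. Then each event below has probability $O(R^{-\kappa})$, uniformly in the given data.
\begin{enumerate}
\item Given a unit linear form $\Lambda$ on $W^{\otimes k}$: the lattice $(\Phi(s_1)\otimes\dots\otimes\Phi(s_k))W_\Z^{\otimes k}$ contains $v\ne0$ with $\|v\|<R^\kappa$ and $|\Lambda(v)|<R^{-1}$.
\item Given $x\in X$ and unit $z\in W$, $\Lambda\in W^*$: we have $\Phi(s)\Gamma=gx$ for some $g$ with $\|g\|\le R^\kappa$ and $|\Lambda(gz)|\le R^{-1}$.
\item Given a nilpotent $N$ with $\|N\|\ge R$: we have $\Delta_{l_0}(N,\Phi(s)\Gamma)\le R^\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $R$ is large.

(1) Let $M=\dim W^{\otimes k}$ and let $Y\in\bigwedge^jW_\Z^{\otimes k}$, $0<j<M$, be nonzero and decomposable. As $G^k$ acts irreducibly on $W^{\otimes k}$, it does not fix $Y$. So $Y$ has a nonzero component, with bounded denominator, in a rational summand $W_1\otimes\dots\otimes W_k$ where some irreducible factor, say $W_1$, is nontrivial. By \eqref{eq:nondiv} there is $s_0\in K$ with $\Phi(s_0)\in B_{O(1)}\Gamma$. Taking $s_2=\dots=s_k=s_0$ and varying $s_1$, we see that the image of $Y$ has supremum $\gg R$ on $K^k$, if $l$ is large.

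Let $h$ multiply $\ker\Lambda$ by $\rho=R^{-1/2M}$ and its orthogonal line by $\rho^{1-M}$. Then Proposition \ref{prop:km} applies to $h\circ(\Phi\otimes\dots\otimes\Phi)$ and $\sigma^{\otimes k}$. A vector as in (1) has $\|hv\|\le\rho R^\kappa+R^{-1/2}$, and (1) follows.

(2) Take $k=\dim W$. Suppose $s_1,\dots,s_k$ all lie in the event, with elements $g_1,\dots,g_k$. A fixed nonzero alternating tensor $v_0\in W_\Z^{\otimes k}$ is invariant under the diagonal action of $G$. Hence $v=(g_1\otimes\dots\otimes g_k)v_0$ belongs to the lattice in (1). We have $\|v\|\ll R^{O(\kappa)}$. Moreover $\Lambda^{\otimes k}(v)$ is a fixed multiple of the determinant of the forms $\Lambda\circ g_i$. These are all small at $z$, so $|\Lambda^{\otimes k}(v)|\ll R^{O(\kappa)-1}$. Apply (1) with $R^{1/2}$ and take a $k$th root.

(3) We have $\max_{0\le r\le1}\|\exp(rN)v\|\gg\|v\|+\|Nv\|$. On each nontrivial $W$ of dimension at most $l_0$ there is a unit form with $|\Lambda(v)|\ll\|Nv\|/R$. Apply (1) with $k=1$ and $R^{1/2}$.
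\end{proof}

\subsection{Patches}
A \emph{patch} is a map $\Phi(s)=u(Ls)g$ with $g\in G$ and $L:\R^m\to\R^d$ linear. Then $\Phi_w$ is a patch with linear part $L_w=LM_w$. Put
\[
H(\Phi)=\min_{v\in\cV}\max_{s\in\conv K}\|\Phi(s)v\|.
\]
Minkowski's theorem gives $H(\Phi)\ll1+\|L\|$, and $e^{-C|w|}H(\Phi)\le H(\Phi_w)\le H(\Phi)$.

Let $N_b=\log u(b)$. On exterior powers $u(b)v=v+N_bv$, and for matrices
\begin{equation}\label{eq:block}
u(b')\begin{pmatrix}B&p\\\psi&\alpha\end{pmatrix}u(-b)=
\begin{pmatrix}B+b'\psi&p+\alpha b'-Bb-\psi(b)b'\\\psi&\alpha-\psi(b)\end{pmatrix}.
\end{equation}
Suppose $v\in\cV$ and $\|\Phi v\|_K\le Q$. Then for $s\in K$ the vector $v_s=\Phi(s)v$ satisfies, in the exterior and adjoint cases respectively,
\begin{equation}\label{eq:flat}
\max_{\|s'\|\le1}\|N_{Ls'}v_s\|\ll Q\qquad\text{or}\qquad\|\psi_{v_s}\|\,\|L\|\ll Q,
\end{equation}
where $\psi_{v_s}$ is the lower left block.

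\begin{prop}\label{prop:compare}
For every $l$ there is $C$ such that $H(\Phi)\le(2+\Delta_l(\Phi))^C$ for all patches.
\end{prop}

\begin{proof}
Put $Q=2+\Delta_l(\Phi)$ and choose $W$ and $v\in W_\Z\setminus\{0\}$ with $\|\Phi v\|_K\le Q$. We may assume that $H(\Phi)$, and hence $T=\|L\|$, exceeds a large power of $Q$. On exterior powers $\Phi$ is affine in $s$, so Proposition \ref{prop:km} applies to $\Phi$. Thus $\Phi(s)\in B_{O(1)}\gamma_s$ with $\gamma_s\in\Gamma$, for $s$ in a set $K'\subset K$ of measure at least $\frac12$.

Take $s\in K'$ and $w$ with $s\in K_w$ and $\|L_w\|\asymp1$. Then $|w|\gg\log T$. Choose $s'\in K_w$ such that $b=L(s'-s)$ has norm $\asymp1$. Lemma \ref{lem:poly}(1) gives $\|(u(b)-1)\Phi(s)v\|\ll QT^{-c}$, so $\Phi(s)v$ is within $O(QT^{-c})$ of $\ker N_b$. The vectors of $W\otimes\C$ killed by some traceless complex matrix of rank one form a closed $G$-invariant variety defined over $\Q$. Its defining integer polynomials have modulus less than $1$ at the integer vector $\gamma_sv$, so they vanish there. Hence the annihilator $\mathfrak s\subsetneq\kg$ of $v$ is a rational subalgebra whose complexification contains a matrix of rank one.

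Let $\cA$ be the unital matrix algebra generated by $\mathfrak s$. We define a set $\cF\subset\cV$ with $Q^{O(1)}$ elements.
\begin{itemize}
\item If $\cA$ is the full matrix algebra, then $\mathfrak s\otimes\C$ is irreducible. An irreducible subalgebra of $\mathfrak{sl}_n(\C)$ containing a rank one matrix is $\mathfrak{sl}_n$ or a conjugate of $\mathfrak{sp}_n$ \cite[Chapter 1]{Katz}. So the vectors of $\bigwedge^2\R^n$ killed by $\mathfrak s$ form a line. Let $\cF$ consist of its primitive vectors.
\item If the radical $\mathcal R$ of $\cA$, which is the kernel of the trace form, is nonzero, let $\cF$ consist of the primitive Pl\"ucker vectors of the proper subspace $\mathcal R\R^n$.
\item Otherwise $\cA\otimes\C$ is semisimple, proper, and contains a rank one matrix. It is therefore not simple, and its centre is not scalar. Let $\cF$ consist of the nonzero traceless integral central elements of $\cA$ with eigenvalues at most $Q^C$. The centre is simultaneously diagonalisable, so each characteristic polynomial occurs at most $n!$ times.
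\end{itemize}
The line, the subspace and the centre depend equivariantly on $v$, and are obtained from it by solving boundedly many linear systems. Since $\|\gamma_sv\|\ll Q$, Cramer's rule gives for each $s\in K'$ some $v_1\in\cF$ with $\|\Phi(s)v_1\|\le Q^{O(1)}$. One $v_1$ serves for a set of measure $Q^{-O(1)}$, and then $\|\Phi v_1\|_K\le Q^{O(1)}$ by Lemma \ref{lem:poly}(2). In the first two cases $\Phi v_1$ is affine and we are done.

In the third case the minimal polynomial $\mu\in\Z[t]$ of $v_1$ has coefficients at most $Q^{O(1)}$ and simple roots, which are thus $Q^{-O(1)}$-separated. Write $\Phi(0)v_1$ in blocks as in \eqref{eq:block}, so that $\|\psi\|\le Q^{O(1)}/T$. The last diagonal entry of $\mu(\Phi(s)v_1)=0$ shows that $\alpha-\psi(Ls)$ is within $Q^{O(1)}/T$ of a root of $\mu$ for each $s\in K$. One root serves on a set of measure $1/n$, so $\|\psi\circ L\|\le Q^{O(1)}/T$ by Lemma \ref{lem:poly}(2). The quadratic term $\psi(Ls)Ls$ is therefore at most $Q^{O(1)}$ on $\conv K$, and the other terms are affine.
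\end{proof}

\begin{prop}\label{prop:cyl}
There is $\kappa>0$ with the following property. If $\Phi$ is a patch with $H(\Phi)\ge R\ge1$, then outside an event of probability $O(R^{-\kappa})$ every prefix $w$ of $\omega$ with $\|L_w\|\ge R$ satisfies $H(\Phi_w)\ge R^\kappa$.
\end{prop}

\begin{proof}
Put $R_0=R^{1/d}$. Let $\cE_w$ be the image of the unit ball under $L_w$. These ellipsoids decrease along $\omega$. If $\|L_w\|\ge R$, let $j(w)$ be the largest $j\le d$ such that the $j$th longest semi-axis of $\cE_w$ is at least $R_0^{d+1-j}$. Then $j(w)$ does not increase along $\omega$.

Suppose $H(\Phi_{w_0})\ge R^{\kappa'}$ and $j(w_0)=j$. Let $Y$ be the span of the $j$ longest axes of $\cE_{w_0}$, and fix a unit vector $e\in Y$. If $w$ extends $w_0$ and $j(w)=j$, then $\cE_w$ lies within $R_0^{d-j}$ of $Y$ and contains a centred $j$-dimensional disc of radius $R_0^{d+1-j}$. So it contains a vector $R_0e+O(1)$. If moreover $H(\Phi_w)\le Q$, then by \eqref{eq:flat}, for all $s\in K_w$ some $v_s\in\Phi(s)\cV$ has norm at most $Q$ and satisfies $\|N_ev_s\|\ll Q/R_0$ or $\|\psi_{v_s}\|\ll Q/R$.

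These conditions do not involve $w$. Apply Proposition \ref{prop:compare} and Lemma \ref{lem:avoid}(1) to $\Phi_{w_0}$. With $Q=R^{\kappa''}$ and $\kappa''$ small in terms of $\kappa'$, such a prefix $w$ exists with conditional probability $O(R^{-\kappa''})$. One letter changes $H$ by a bounded factor, so we can restart at the first prefix where $j(w)$ drops. Starting from the empty word, at most $d$ rounds are needed.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We use two results whose proofs, independent of this section, are given in Section \ref{sec:unip} and Appendix \ref{sec:flat}.

\begin{thm}\label{thm:unip}
For every $\eps>0$ there are $l,A\ge1$ and $\eta\in(0,1)$ such that the following holds for small $\delta$. Let $E\subset X$ be Borel with $m_X(B_\delta E)\le\delta^\eps$. If $N$ is nilpotent and $\Delta_l(N,y)\ge\delta^{-A}$, then
\[
\operatorname{Leb}\{r\in[0,1]:\exp(rN)y\in E\}\le\delta^\eta.
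\]
\end{thm}

Let $\mathbf N_m=\R^m\oplus\bigwedge^2\R^m$ be the free two-step nilpotent group, with product $(x,c)(x',c')=(x+x',c+c'+\frac12x\wedge x')$.

\begin{prop}\label{prop:flat}
For every $\eps>0$ there is $k$ with the following property. Let $\mathbf n=s_{2k}^{-1}s_{2k-1}\cdots s_2^{-1}s_1\in\mathbf N_m$, where the $s_i\in\R^m$ are independent with law $\sigma$. For every Borel set $\mathcal U$ and $\rho\in(0,1)$, the $\rho$-neighbourhood of $\mathcal U$ has volume $\gg\rho^\eps\,\PP(\mathbf n\in\mathcal U)^2$.
\end{prop}

\subsection{Nearby patches}

\begin{lemma}\label{lem:near}
Let $\xi(s)=u(L's)\,g\,u(-Ls)$, where $g\in G$ has lower left block $\psi$. Suppose $\|\xi\|_K\le Q$ and $T=\|L'\|\ge1$, and put $\varepsilon=Q^CT^{-c}$. Then $\|\psi\|\ll Q/T$ and $\|\psi\circ L\|\ll\varepsilon$. Moreover $\|\xi-g\exp Y\|_K\ll\varepsilon$, where $Y$ is a polynomial of degree at most $3$ with $Y(0)=0$, taking values in a Lie algebra of nilpotent matrices of step at most two.
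\end{lemma}

\begin{proof}
We may assume $\varepsilon$ is small. Use the notation of \eqref{eq:block}. The upper left block gives $\|\psi\|\ll Q/T$. Since $\det\xi=1$,
\[
\det(B+L's\,\psi)\cdot(\alpha-\psi(Ls))=1+O(Q^n/T)\qquad(s\in K).
\]
In particular $|\det B|\gg1/Q$. The first factor is $(1+\psi'(L's))\det B$ with $\psi'=\psi B^{-1}$. Lemma \ref{lem:poly}(3) shows that $\psi\circ L$ and $\psi'\circ L'$ are $O(\varepsilon)$.

Write $\psi'=\|\psi'\|\hat\psi$ with $\|\hat\psi\|=1$, and let $x(s)$ be the orthogonal projection of $\|\psi'\|L's$ to $\ker\hat\psi$. After enlarging $C$,
\[
\xi(s)g^{-1}=\begin{pmatrix}1+x(s)\hat\psi&x'(s)\\0&1\end{pmatrix}+O(\varepsilon)\qquad(s\in K),
\]
with $x'$ quadratic and $x'(0)=0$. The displayed matrix lies in the unipotent group of the flag $\ker\hat\psi\subset\R^d\subset\R^n$. Let $Y$ be its logarithm conjugated by $g^{-1}$.
\end{proof}

\subsection{Small sets of states}
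A \emph{state} is a pair $(y,\sL)$ with $y\in X$ and $\sL:\R^m\to\kg$ affine. We use the norm $\|\sL\|_K$ on the second coordinate, and let $G$ act by $g(y,\sL)=(gy,\Ad(g)\sL)$. For a patch $\Phi$, a word $\omega\in\Omega$ with $s=s(\omega)$, and $j\ge0$, put
\[
\Theta_j(\Phi,\omega)=\bigl(\Phi(s)\Gamma,\ \log(\Phi_{\omega|_j}(\cdot)\Phi(s)^{-1})\bigr).
\]
The second coordinate has norm $\asymp\|L_{\omega|_j}\|$, and $\Theta_{|w|+j}(\Phi,w\omega)=\Theta_j(\Phi_w,\omega)$. For a set $\cE$ of states let $\pi(\Phi,\cE)$ be the probability that $\Theta_j(\Phi,\omega)\in\cE$ for some $j$.

\begin{prop}\label{prop:small}
For every $\eps>0$ there are $A',\eta'>0$ such that the following holds for small $\delta$. Let $\cE$ be a Borel set of states with $\inj(y)\ge\delta$ and $1\le\|\sL\|_K\le\delta^{-1}$. Suppose that for every $\sL_0$ the set
\[
E(\sL_0)=\{y:(y,\sL)\in\cE\text{ for some }\sL\text{ with }\|\sL-\sL_0\|_K\le\delta\}
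\]
satisfies $m_X(B_{2\delta}E(\sL_0))\le\delta^\eps$. Then $\pi(\Phi,\cE)\le\delta^{\eta'}$ for every patch with $H(\Phi)\ge\delta^{-A'}$.
\end{prop}

\begin{proof}
Let $l,A,\eta$ be given by Theorem \ref{thm:unip}. We choose in turn large constants $C_0,C_1,C_2$, then the integer $k$ of Proposition \ref{prop:flat} for $\nu_*\sigma$ and the exponent $\eta/4C_2$, then large $C_3,C_4,I$. Each depends on its predecessors. Put
\[
q=\lceil C_1|\log\delta|\rceil,\qquad\rho=\delta^{C_2},\qquad\eps_1=\eta/100k,\qquad A'=C_4^{2I+1}.
\]
The number $\eta'$ is chosen last. Suppose the conclusion fails.

\smallskip
\emph{Step 1: a nearly minimal counterexample.}
Partition $\cE$ into at most $\delta^{-O(C_3)}$ cells of diameter at most $\delta^{C_3}$. For $0\le i\le I$ put $T_i=\delta^{-C_4^{2(I-i)+1}}$ and $p_i=\delta^{10^i\eta'}$. Let $\cN_i$ be the least number of cells in a union $\cF$ such that $\pi(\Phi,\cF)\ge p_i$ for some patch with $H(\Phi)\ge T_i$. Since $1\le\cN_i\le\delta^{-O(C_3)}$, some $i<I$ has $\cN_{i+1}\ge\delta^{\eps_1}\cN_i$.

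Fix $\Phi$ and $\cF$ realising $\cN=\cN_i$, and put $p=p_i$, $T=T_{i+1}$, $S=T^{C_4}$. Then $H(\Phi)\ge S^{C_4}$, $\pi(\Phi,\cF)\ge p$, and
\begin{equation}\label{eq:min}
\pi(\Psi,\cF')<p^{10}\quad\text{if $H(\Psi)\ge T$ and $\cF'$ consists of fewer than $\delta^{\eps_1}\cN$ cells.}
\end{equation}
By the choice of $\eta'$, every power of $p$ occurring below lies between $\delta^{\eps_1}$ and $\delta^{-\eps_1}$.

\smallskip
\emph{Step 2: many pasts with one future.}
Write $\omega=w\zeta$, where $w$ is the first prefix with $\|L_w\|\le S$. Then $\|L_w\|\asymp S$, and $\zeta$ has law $\PP$ and is independent of $w$. If $\Theta_h(\Phi_w,\zeta)\in\cF$ then $h\asymp\log S$. So we can fix $h$ for which this event has probability $\gg p/\log S$. On it the linear part of $\Phi_{w\zeta|_{h-h_1}}$ has norm $\gg e^{ch_1}$ for any $h_1\le h$. By Proposition \ref{prop:cyl} there is $h_1=O(\log T)$ such that
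\[
\cA=\{(w,\zeta):\Theta_h(\Phi_w,\zeta)\in\cF,\ H(\Phi_{w\zeta|_{h-h_1}})\ge T^2\}
\]
has probability at least $2p^2$.

The part of $\cA$ where $\PP(\cA\mid w,\zeta|_j)<p^2$ for some $j$ has probability at most $p^2$, as one sees by stopping at the first such $j$. Hence we can fix $\zeta$ and a set $\cW$ of words $w$, with $\PP(\cW)\ge p^2$, such that
\begin{equation}\label{eq:future}
(w,\zeta)\in\cA\quad\text{and}\quad\PP(\cA\mid w,\zeta|_j)\ge p^2\qquad(w\in\cW,\ j\ge0).
\end{equation}
Let $J=\lfloor(h-h_1)/q\rfloor$, which is bounded independently of $\delta$ and $\eta'$, and let $v_j=\zeta|_{jq}$. On $\cW$ define pseudometrics
\[
D_j(w,w')=\min_{\gamma\in\Gamma}\max_{s\in K}\dist\bigl(\Phi_{w'v_j}(s)\gamma,\Phi_{wv_j}(s)\bigr).
\]
A \emph{$j$-ball} is a closed $D_j$-ball in $\cW$ of radius $5^{-j}$.

The patches $\Phi_{wv_J}$ have height at least $1$ and linear part at most $T^{O(1)}$. Their base points therefore have injectivity radius at least $T^{-O(1)}$. So $T^{O(1)}$ $J$-balls cover $\cW$.

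On the other hand, each $1$-ball has probability at most $S^{-c}$. To see this, let $w$ be its centre and $w'$ a member. By Lemma \ref{lem:poly}(1), some $\xi=\Phi_{w'}\gamma\Phi_w^{-1}$ has $\|\xi\|_K\le e^{O(q)}$. With $a=a(S,\dots,S)$ and $x=a^{-1}\Phi_w(0)\Gamma$,
\[
a^{-1}\Phi_{w'}(s)\Gamma=g_sx,\qquad g_s=u(L_{w'}s/S)\,a^{-1}\xi(0)a.
\]
The lower left block of $g_s$ is $S\psi$, in the notation of Lemma \ref{lem:near}. That lemma gives $\|g_s\|\le e^{O(q)}$ for $s\in K$. It also shows that the last coordinate of $g_se$ is at most $S^{-c}$, where $e\in\R^d\subset\R^n$ is a unit vector along the longest axis of $L_w$. Both $x$ and $e$ depend only on $w$. The claim follows from Lemma \ref{lem:avoid}(2) for $a^{-1}\Phi$, whose hypothesis holds by Proposition \ref{prop:compare}.

Suppose that for each $1\le j<J$ every $(j+1)$-ball were covered by at most $p^{-3}$ $j$-balls. Then $p^2\le T^{O(1)}p^{-3J}S^{-c}$, which is false. So some $(j+1)$-ball contains more than $p^{-3}$ words at mutual $D_j$-distance greater than $5^{-j}$. By \eqref{eq:future} and Cauchy--Schwarz, there are two of them, $w$ and $w'$, such that
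\[
\cA'=\{\omega:(w,v_{j-1}\omega)\in\cA\text{ and }(w',v_{j-1}\omega)\in\cA\}
\]
has probability at least $p^4/2$. Let $\gamma$ realise $D_{j+1}(w,w')$, and put
\[
\Psi=\Phi_{wv_{j-1}},\qquad\Psi'=\Phi_{w'v_{j-1}}\gamma,\qquad\xi=\Psi'\Psi^{-1}.
\]
Both patches have height at least $T^2$.

On a cylinder of depth $2q$ the map $\xi$ stays within $2\cdot5^{-j-1}$ of $1$. On the cylinder of depth $q$ containing it, $\xi$ reaches distance more than $5^{-j}$ from $1$. By Lemma \ref{lem:poly}(1), $e^{cq}\le\|\xi\|_K\le e^{O(q)}$. Lemma \ref{lem:near} gives $\xi=g\exp Y+O(T^{-c})$ on $K$. Since $\xi$ is bounded at one point of $K$, it follows that $e^{cq}\le\|Y\|_K\le e^{O(q)}$.

By Lemma \ref{lem:veronese}, $Y=\iota\circ\nu$ on $K$ with $\iota$ linear, and $\exp\circ\,\iota$ extends to a homomorphism $\tilde\iota:\mathbf N_{m'}\to G$. Fix a unit vector $Z\in\R^{m'}$ with $\|\iota Z\|\ge e^{cq}$. Define $\varepsilon>0$ and the nilpotent matrix $N$ by
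\[
N=\varepsilon\,\iota Z,\qquad\|N\|=\delta^{-C_0}.
\]

\smallskip
\emph{Step 3: weak invariance.}
Call $(y,\sL)\in\cE$ \emph{good} if $\Delta_l(N,y)\ge2\delta^{-A}$. With $h'=h-(j-1)q$, every $\omega\in\cA'$ gives two states $\Theta(\omega)=\Theta_{h'}(\Psi,\omega)$ and $\Theta'(\omega)=\Theta_{h'}(\Psi',\omega)$ in $\cF$. By Proposition \ref{prop:compare} and Lemma \ref{lem:avoid}(3), we can remove probability $O(\delta)$ from $\cA'$ so that $\Theta(\omega)$ is always good. We still have $\PP(\cA')\ge2p^5$.

Consider words $z$ of length $\lfloor c\log T\rfloor\le h'$, with $c$ so small that $\Psi_z$ and $\Psi'_z$ have height at least $T$. Put $g_z=g\exp Y(\phi_z(0))$. On $K_z$ we have $\xi=g_z+O(T^{-c})$. So $\Theta'(\omega)$ is within $\delta^{C_3}$ of $g_z\Theta(\omega)$ whenever $\omega\in\cA'$ begins with $z$.

The words $z$ with $\PP(\cA'\mid z)\ge p^5$ have total probability at least $p^5$. For each of them form a bipartite graph on two copies of the cells of $\cF$: join the cell of $\Theta(\omega)$ on the left to that of $\Theta'(\omega)$ on the right, for all $\omega\in\cA'$ beginning with $z$. Take a maximal matching. Its left ends $\cF'$ and right ends $\cF''$ meet every edge, so
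\[
p^5\le\pi(\Psi_z,\cF')+\pi(\Psi'_z,\cF'').
\]
By \eqref{eq:min} the matching has at least $\delta^{\eps_1}\cN$ edges. Give these edges label $z$ and weight $\PP(z)$.

The union of the matchings has $2\cN$ vertices and weight at least $p^5\delta^{\eps_1}\cN$. Delete vertices of weighted degree less than $\delta^{2\eps_1}$ one at a time. A nonempty graph remains, in which all weighted degrees are at least $\delta^{2\eps_1}$ and the labels at each vertex are distinct. Fix a state $\Theta_0$ in one of its left cells. The label sequences of paths of length $2k$ from this cell have probability at least $\delta^{4k\eps_1}$. For each such sequence,
\[
g_{z_{2k}}^{-1}g_{z_{2k-1}}\cdots g_{z_2}^{-1}g_{z_1}\Theta_0
\]
is within $e^{O(kq)}\delta^{C_3}\le\rho$ of a good state. The factors $g$ cancel in this product. By Proposition \ref{prop:flat} there is a closed set $\mathcal U\subset\mathbf N_{m'}$, bounded in terms of $k$ and of volume $\gg\delta^{\eta/3}$, such that $\tilde\iota(\mathbf n)\Theta_0$ is within $\rho^{1/2}$ of a good state for all $\mathbf n\in\mathcal U$.

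\smallskip
\emph{Step 4: a unipotent orbit.}
By Fubini's theorem there is $\mathbf n_0$ such that $\mathcal R=\{r\in[0,1]:(rZ)\mathbf n_0\in\mathcal U\}$ has measure at least $\delta^{\eta/2}$. Write
\[
(y_r,\sL_r)=\exp(r\iota Z)\,\tilde\iota(\mathbf n_0)\Theta_0.
\]
The polynomial $r\mapsto\sL_r$ has bounded degree and norm at most $2/\delta$ on $\mathcal R$. By Lemma \ref{lem:poly}(2) for Lebesgue measure, it is $\delta^{-O(1)}$-Lipschitz on $[0,1]$.

Choose $r_0\in\mathcal R$ such that $\mathcal R$ has density $\gg\delta^{\eta/2}$ in $[r_0,r_0+\varepsilon]$. Since $\varepsilon\le\delta^{-C_0}e^{-cq}$, the map $\sL_r$ varies by less than $\delta/2$ there. Hence $\exp(rN)y_{r_0}\in B_\delta E(\sL_{r_0})$ for a set of $r\in[0,1]$ of measure $\gg\delta^{\eta/2}$. Also $\Delta_l(N,y_{r_0})\ge\delta^{-A}$, because $(y_{r_0},\sL_{r_0})$ is within $\rho^{1/2}$ of a good state. This contradicts Theorem \ref{thm:unip}.
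\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\sigma$ is a point mass, then $H\ll1$ and $\cD_\sigma\asymp1$. Otherwise the affine hull of $K$ is preserved by the maps $\phi_i$, and we identify it isometrically with $\R^m$ so that $0\in K$. Write $g$ as an orthogonal matrix times an upper triangular one. The orthogonal factor changes $H$ and $\cD_\sigma$ by bounded factors, and the triangular one normalises $u(\R^d)$. So it suffices to treat the law of $\Phi(s)\Gamma$ for a patch $\Phi$, with $H=H(\Phi)$.

\emph{Upper bound.} Let $\|f\|_{\rm Lip}\ll1$ and $m_X(f)=0$. We may assume $H$ is large. Let $R=H^{c_2}$ with $c_2$ small, and $\delta=R^{-4}$. Let $j$ be the first index with $\|L_{\omega|_j}\|\le R$. Then
\[
\int f(\Phi(s)\Gamma)\dd\sigma=\mathbb E\,F(\Theta_j(\Phi,\omega)),\qquad F(y,\sL)=\int f(\exp(\sL(s))y)\dd\sigma(s).
\]
The maps $\sL$ that occur take values in $\log u(\R^d)$ and satisfy $\|\sL\|_K\asymp\osc\sL\asymp R$. For such $\sL$, \eqref{eq:mix} and Lemma \ref{lem:poly}(2) give
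\[
\int F(y,\sL)^2\dd m_X(y)\ll\iint(1+\|\sL(s)-\sL(s')\|)^{-c}\dd\sigma\dd\sigma\ll R^{-3c_1}
\]
for some $c_1\in(0,1)$, and $F$ is $O(R^2)$-Lipschitz on these states. Let $\cE$ consist of those with $\inj(y)\ge\delta$ and $|F|\ge R^{-c_1}$. By Chebyshev's inequality $\cE$ satisfies the hypothesis of Proposition \ref{prop:small} with $\eps=c_1/5$. If $4c_2A'\le1$, that proposition and \eqref{eq:nondiv} bound the integral by $O(R^{-c_1}+\delta^{\eta'}+\delta^c)$.

\emph{Lower bound.} Put $Q=2+H$ and $\Sigma=\Phi(K)\Gamma$. It suffices to find $\rho\ge Q^{-C}$ with $m_X(B_\rho\Sigma)\le\frac12$, since we can then test against $\max(0,\rho-\dist(\cdot,\Sigma))$. Let $A$ be a large constant. If $\|L\|\le Q^A$, then $m_X(B_\rho\Sigma)\ll(Q^A/\rho)^d\rho^{\dim G}$, which is enough.

Otherwise put $R=Q^{A/2}$ and $\rho=Q^{-A}$. By \eqref{eq:flat}, $B_\rho\Sigma$ lies in an open set $\mathcal O$ of lattices as described in Lemma \ref{lem:avoid}(1), with $k=1$. The translates $a(t,\dots,t)u(s)\Gamma$ of Lebesgue measure on $[0,1]^d$ have heights tending to infinity, by \eqref{eq:cone} below, and they converge to $m_X$. By Proposition \ref{prop:compare} and Lemma \ref{lem:avoid}(1) they eventually give $\mathcal O$ mass $O(R^{-\kappa})$. Hence $m_X(\mathcal O)\le\frac12$ if $A$ is large.
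\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:cone} and \ref{cor:hull}]
Let $\sigma$ be non-degenerate on $\R^d$. For $v=v'+v''\wedge e_n$, the component of $u(s)v$ in $\bigwedge^j\R^d$ is $v'+v''\wedge s$. For $v\in\kg$, the upper right block of $u(s)v$ is given by \eqref{eq:block}. In both cases this polynomial vanishes identically only if $v=0$, so its maximum on $\conv K$ is $\gg\|v\|$. For $\bt\in\R^d_{\ge1}$, the element $a(\bt)$ multiplies each of its coordinates by at least $(\min t_i)^{1/n}$, and one of them by at least $(\max t_i)^{1/n}$. The first fact gives
\begin{equation}\label{eq:cone}
H(a(\bt),x)\gg(\min_it_i)^{1/n}\inj(x)^C,
\end{equation}
and \eqref{eq:zhang} follows after decreasing $c$. For Diophantine $x$ the second fact gives
\[
H(a(\bt),x)\gg\inf_{r>0}\bigl(r+(\max_it_i)^{1/n}(2+r)^{-\tau}\bigr),
\]
which proves (2). If instead $K\subset\{\psi(s)=\alpha\}$ with $\psi\ne0$, choose $x$ whose dual lattice contains $v=(\psi,\alpha)\in(\R^n)^*\cong\bigwedge^d\R^n$. Then $u(s)v=(\psi,0)$ on $\conv K$, so $H(a(t,\dots,t),x)\to0$ and \eqref{eq:zhang} fails.

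For Corollary \ref{cor:hull}, the maxima of a quadratic polynomial over two fixed convex bodies with the same affine hull are comparable. So the two heights are comparable.
\end{proof}

\section{Proof of Theorem \ref{thm:unip}}\label{sec:unip}

Here the results of Sections \ref{sec:prelim} and \ref{sec:height} are used only for Lebesgue measure on cubes. We assume $\eps\le1$. Replacing $(\delta,\eps)$ by $(\delta/2,\eps/2)$, we may always apply an inductive hypothesis to $B_{\delta/2}E$ in place of $E$.

\subsection{Subgroups of a horospherical group}
There are finitely many nilpotent conjugacy classes in $\kg$. Each nonzero one has a representative $N_0$ belonging to an $\mathfrak{sl}_2$-triple with diagonal semisimple element $h_0$. Fix such a pair. Let $a_t=\exp(th_0)$ and let $\kg_j$ be the $j$-eigenspace of $\ad h_0$. Then $N_0\in\kg_2$, and $(\ad N_0)^j:\kg_{-j}\to\kg_j$ is bijective. Let $U^+$ and $P^-$ be the unipotent and parabolic subgroups with Lie algebras $\bigoplus_{j>0}\kg_j$ and $\bigoplus_{j\le0}\kg_j$.

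By \cite{HS} there is a right-invariant metric $d_+(u,u')=|uu'^{-1}|$ on $U^+$, inducing its topology, with $|a_tua_{-t}|=e^t|u|$. Let $\mathscr U$ be the family of connected subgroups $V\subset U^+$ whose Lie algebra $\kv$ contains $N_0$. For $V\in\mathscr U$, with Haar measure $\vol$, put
\[
V[t]=\{v\in V:|v|\le e^t\},\qquad\den_V(E;y,t)=\frac{\vol\{v\in V[t]:vy\in E\}}{\vol V[t]}.
\]
Conjugating by $a_{-t}$ shows, uniformly in $V$ and $t$, that $\vol V[t+1]\ll\vol V[t]$, and that there is a centred parallelepiped $\Pi_t\subset\kv$ with $V[t]\subset\exp\Pi_t\subset V[t+O(1)]$. We identify $\Pi_t$ linearly with a cube. Put $\Delta_l(y,t)=\Delta_l(e^{2t}N_0,y)$. For $y=g\Gamma$, the map $\Pi_t\ni Z\mapsto\exp(Z)g$ has $\Delta_l\gg\Delta_l(y,t)$. This is how we apply \eqref{eq:nondiv} and Lemma \ref{lem:avoid}.

For $F\subset V[t]$ and $t'\le t$, covering by balls about a maximal separated subset gives
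\begin{equation}\label{eq:cover}
\vol\{v\in F:\vol(F\cap V[t']v)<\theta\vol V[t']\}\ll\theta\vol V[t].
\end{equation}

\begin{prop}\label{prop:V}
For every $\eps>0$ there are $l,A,\eta>0$ such that for small $\delta$ the following holds. If $V\in\mathscr U$, $m_X(B_\delta E)\le\delta^\eps$ and $\Delta_l(y,t)\ge\delta^{-A}$, then $\den_V(E;y,t)\le\delta^\eta$.
\end{prop}

By Minkowski's theorem the hypothesis forces $e^t\ge\delta^{-cA}$. Likewise $\|N\|\ge\delta^{-cA}$ in Theorem \ref{thm:unip}.

\begin{proof}[Proof of Theorem \ref{thm:unip} assuming Proposition \ref{prop:V}]
We use induction on the dimension of the conjugacy class $\mathcal O$ of $N$. Its boundary $\partial\mathcal O=\overline{\mathcal O}\setminus\mathcal O$ consists of smaller classes. Put $\hat N=N/\|N\|$ and $R=\delta^{-C_0}$ with $C_0$ large.

Suppose $\hat N$ is within $R^{-3n}$ of some $N'\in\partial\mathcal O$. Then $\exp(rR\hat N)$ is within $\delta/2$ of $\exp(rRN')$ for $0\le r\le1$. By Lemma \ref{lem:avoid}(3), the inductive hypothesis applies to $RN'$ and $\exp(r_0N)y$ for all $r_0\in[0,1]$ outside a set of measure $\delta$. Averaging over $r_0$ gives the result, with a further error $R/\|N\|$.

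Otherwise $\hat N=\Ad(g)N_0$ with $\|g\|\le R^{O(1)}$. Indeed, on the compact set of unit vectors of $\overline{\mathcal O}$ at distance at least $R^{-3n}$ from $\partial\mathcal O$, the least such $\|g\|$ has a finite supremum, which is a semialgebraic function of $R$. The set $g^{-1}E$ satisfies the smallness hypothesis with $(\delta^{C'},\eps/C')$ for some $C'=O(C_0)$. Apply Proposition \ref{prop:V} to $V=\exp(\R N_0)$ and $g^{-1}y$, taking $A$ large.
\end{proof}

\subsection{Holonomy}
Let $\beta>0$ be small, $t\ge|\log\beta|$, and $g\in a_tB_{\sqrt\beta}\,a_{-t}$. For $u\in U^+$ with $|u|\ll e^t$ write
\[
ug=b\,(u\cdot g),\qquad b\in P^-,\quad u\cdot g\in U^+.
\]
This is the right action of $G$ on $P^-\backslash G$ in its open cell. Conjugating by $a_{-t}$ shows that $d_+(u\cdot g,u)=o(e^t)$ as $\beta\to0$, and that $a_{-t}ba_t$ and $b$ are $O(\sqrt\beta)$-close to $1$. Also
\begin{equation}\label{eq:cocycle}
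(u'u)\cdot g=(u'\cdot b)(u\cdot g).
\end{equation}
For $|u'|\ll e^t$ we have $|u'\cdot b|\le2|u'|$: conjugate by $a_{-t'}$ with $t'\le t$ so that $|u'|\asymp1$, and note that $b$ stays close to $1$. Hence $u\mapsto u\cdot g$ is $2$-bi-Lipschitz for $d_+$. Define the \emph{deviation}
\[
\dev_t(g)=\max_{w\in V[t]}d_+(w\cdot g,V).
\]
For two such elements $g,g'$ and bounded $r$, the Lipschitz property gives
\begin{equation}\label{eq:triangle}
\dev_t(g),\dev_t(g')\le r\quad\Longrightarrow\quad\dev_{t-1}(gg')\le3r.
\end{equation}

Choose a chain of subalgebras from $\kv$ to the Lie algebra of $U^+$, each an ideal of codimension one in the next, and an orthonormal basis $X_1,\dots,X_e$ of the orthogonal complement of $\kv$ adapted to it. Each $u\in U^+$ is uniquely $\varsigma(z(u))v$, with $v\in V$ and $\varsigma(z)=\exp(z_1X_1)\cdots\exp(z_eX_e)$. The map $z$ is polynomial, with degree and coefficients bounded uniformly in $V$. So $2+\|z(u)\|$ and $2+d_+(u,V)$ are bounded by powers of each other. Gaussian elimination, after conjugation by $a_{-t}$, gives
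\begin{equation}\label{eq:rational}
z(w\cdot g)=(1+O(\sqrt\beta))\,P(w)\qquad(w\in V[t+O(1)]),
\end{equation}
where the factor is a scalar and $P$ is a polynomial of bounded degree in $\log w$.

\subsection{Proof of Proposition \ref{prop:V}}
We use descending induction on $\dim V$, and suppose that $\den_V(E;y,t)>\delta^\eta$.

\smallskip
\emph{The case $V=U^+$.} Let $t'=C_0|\log\delta|$ with $C_0$ large. By \eqref{eq:nondiv} and \eqref{eq:cover}, for large $A$ and small $\eta$ there is $y'$ with $\den_V(E;y',t')\gg\delta^\eta$ such that $x=a_{-t'}y'$ has $\inj(x)\ge\delta$. Put $\mathcal O=(B_{c\delta}\cap P^-)V[0]$, and let $|\mathcal O|$ be its Haar measure. Choose $O(1/\delta)$-Lipschitz functions with
\[
1_{B_{\delta/2}E}\le f\le1_{B_\delta E},\qquad1_{\mathcal O}\le\chi\le1_{B_\delta\mathcal O}.
\]
The push-forward of $\chi$ under $g\mapsto gx$ has Lipschitz norm at most $\delta^{-O(1)}$. By \eqref{eq:mix},
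\[
\delta^\eta|\mathcal O|\ll\int_G\chi(g)f(a_{t'}gx)\dd g\ll\delta^\eps|\mathcal O|+\delta^{-O(1)}e^{-ct'}.
\]
This is false if $\eta<\eps$ and $C_0$ is large.

\smallskip
Now let $V\ne U^+$, and let $l_0,A_0$ and $\eta_0<1$ be constants for dimension $\dim V+1$ and the set $B_{\delta/2}E$. Choose in turn large $C_0,C_1,C_2,C_3,I$, then $l,A$, and last a small $\eta$. Put
\[
t_*=C_0|\log\delta|,\quad q=C_1|\log\delta|,\quad\tau_i=C_3^{2(I-i)+1}|\log\delta|,\quad\eps_1=\eta_0/10.
\]
Let $W$ be the irreducible representation on the sections of a sufficiently ample line bundle over $P^-\backslash G$. Evaluation at the base point is a linear form $\Lambda$ with $P^-$-invariant kernel, and every linear function of $\log u$ on $U^+$ has the form $\Lambda(uz_0)$ with $z_0\in W$. Let $l_1$ be given by Lemma \ref{lem:avoid}(2) for $W$.

\smallskip
\emph{Step 1: a nearly minimal counterexample.}
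By \eqref{eq:nondiv} and Lemma \ref{lem:avoid}(3), at the cost of halving its density we may shrink $E$ so that all $y'\in E$ satisfy
\begin{equation}\label{eq:dioph}
\inj(y')\ge\delta,\qquad\Delta_{l_0}(y',t_*)\ge2\delta^{-A_0},\qquad\Delta_{l_1}(y',\tau_i)\ge e^{c\tau_i}\quad(0\le i\le I).
\end{equation}
Partition $E$ into at most $\delta^{-O(C_2)}$ cells of diameter at most $\delta^{C_2}$. Put $p_i=\delta^{2\cdot10^i\eta}$. Let $\cN_i$ be the least number of cells in a union $F$ with $\den_V(F;y_0,\tau_i)\ge p_i$ for some $y_0\in E$. By \eqref{eq:cover}, $F=E$ qualifies for every $i$. Hence some $i<I$ has $\cN_{i+1}\ge\delta^{\eps_1}\cN_i$. Fix $F,y_0$ realising $\cN_i$ and put
\[
p=p_i,\quad\tau=\tau_{i+1},\quad\beta=e^{-\tau},\quad t_j=2\tau+jq,\quad J=\lceil C_3\tau/q\rceil.
\]
As before, $J$ is bounded independently of $\delta$ and $\eta$, and the powers of $p$ that occur lie between $\delta^{\eps_1}$ and $\delta^{-\eps_1}$.

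\smallskip
\emph{Step 2: nearby orbits must separate.}
By \eqref{eq:cover} and \eqref{eq:nondiv}, a proportion $\gg p$ of $v\in V[\tau_i]$ satisfy
\begin{equation}\label{eq:dense}
vy_0\in F,\qquad\inj(a_{-t_J}vy_0)\ge\delta,\qquad\den_V(F;vy_0,t_j)\gg p\quad(0\le j\le J+1).
\end{equation}
Among them we find a set $F_0$, of proportion at least $e^{-O(\tau)}$, and a point $x_0$ with $vy_0=g_vx_0$ and $g_v\in B_{e^{-C\tau}}$ for $v\in F_0$. Put $g_{v,v'}=g_vg_{v'}^{-1}$, $r_0=1$ and $r_{j+1}=3(r_j+1)$. Call a subset of $F_0$ a \emph{$j$-class} if all its pairs satisfy
\[
a_{-t_j}g_{v,v'}a_{t_j}\in B_\beta,\qquad\dev_{t_j-1}(g_{v,v'})\le r_j.
\]
For $C$ large, $F_0$ is a $0$-class. Two elements of a $j$-class are \emph{separated} if $\dev_{t_{j+1}}$ exceeds $r_j+1$ at $g_{v,v'}$ or at $g_{v',v}$.

We claim that for some $j<J$ a $j$-class contains more than $p^{-3}$ pairwise separated elements. Suppose not. By \eqref{eq:triangle}, each $j$-class then splits into at most $p^{-3}$ pieces on which $\dev_{t_{j+1}-1}\le r_{j+1}$. We estimate the number of $(j+1)$-classes needed to cover a piece.

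Put $t=t_{j+1}$ and $\kv_t=\Ad(a_{-t})\kv$. Fix $v'$ in the piece, and for $v$ in the piece write $a_{-t}g_{v,v'}a_t=\exp Y$. The components of $Y$ satisfy $\|Y_{-k}\|\ll\beta e^{kq}$ for all $k\in\Z$. So $e^{O(q)}$ classes always suffice.

Let $\pi_+$ be the projection to $\bigoplus_{k>0}\kg_k$. For $w=\exp(rN_0)$ with $|r|\le c$,
\[
w\cdot\exp Y=\exp\bigl(\pi_+\Ad(w)Y+O(\|Y\|^2)\bigr)w,
\]
and by the deviation bound this is within $O(e^{-t})$ of $\exp\kv_t$. Taking coefficients in $r$, we find that every $\pi_+(\ad N_0)^kY$ is within $\beta^{3/2}$ of $\kv_t$. Call $t$ \emph{regular} if $\kv_t$ is within $\beta$ of a graded subspace $\bigoplus_k\mathfrak w_k$ in the Grassmannian. In that case $(\ad N_0)^kY_{-k}$ is within $O(\beta^{3/2})$ of $\mathfrak w_k$. So $Y_{-k}$ is that close to a fixed subspace of dimension $\dim\mathfrak w_k$. For regular $t$ the number of classes needed is therefore
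\[
\ll\prod_{k>0}e^{kq\dim\mathfrak w_k}\asymp\frac{\vol V[t_{j+1}]}{\vol V[t_j]}.
\]
Decompose the Pl\"ucker vector of $\kv_t$ into $h_0$-eigenvectors. Outside $O(1)$ intervals of $t$ of length $O(\tau)$, one component exceeds the others by a factor $e^{C\tau}$, and then $t$ is regular by \eqref{eq:loj}. The irregular steps thus cost $e^{O(\tau)}$ in total. With $t=t_J$, we obtain a $J$-class $F_J$ such that
\begin{equation}\label{eq:big}
\frac{\vol F_J}{\vol V[\tau_i]}\ge e^{-O(\tau)}\frac{\vol V[0]}{\vol V[t]}.
\end{equation}

If $v,wv\in F_J$ with $w\in V[t]$, then $a_{-t}w^{-1}g_{wv,v}a_t$ is a bounded element fixing $a_{-t}vy_0$. By \eqref{eq:dense} there are at most $\delta^{-O(1)}$ such elements, and two values of $w$ giving the same one differ by an element of $V[0]$. So $\vol(F_J\cap V[t]v)\le\delta^{-O(1)}\vol V[0]$. Taking a maximal $e^t$-separated subset of $F_J$, we deduce from \eqref{eq:big} that
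\[
\vol(V[t-1]F_J)\ge e^{-O(\tau)}\vol V[\tau_i].
\]

On the other hand, fix $v'\in F_J$ and put $x=a_{-t}v'y_0$. For $w\in V[t-1]$ and $v\in F_J$ we have $a_{-t}wvy_0=gx$, where $g=a_{-t}wg_{v,v'}a_t$ is bounded and within $O(e^{-t})$ of $P^-\exp\kv_t$. Since $V\ne U^+$, there is a unit $z_0\in W$ with $\Lambda(P^-\exp(\kv_t)z_0)=0$. So $|\Lambda(gz_0)|\ll e^{-t}$. By Lemma \ref{lem:avoid}(2), which applies by \eqref{eq:dioph} because $\tau_i=C_3^2\tau$,
\[
\vol(V[t-1]F_J)\le e^{-ct}\vol V[\tau_i].
\]
As $t\ge C_3\tau$, the two bounds are incompatible. This proves the claim.

\smallskip
\emph{Step 3: weak invariance.}
Take $j$ and pairwise separated $v_1,v_2,\dots$ from the claim. Put $t=t_{j+2}$, $y_k=v_ky_0$, $g_k=g_{v_k,v_1}$ and $A_k=\{w\in V[t]:wy_k\in F\}$. For any two of the $v_k$, the polynomial in \eqref{eq:rational} is bounded on $V[t_j-1]$, hence at most $e^{O(q)}$ on $V[t+O(1)]$. Fix $q'=O(q)$, with $q'\ge q$, so large that $|\varsigma(z)|\le e^{q'}$ for all $z$ of this size. For $u\in V$ put
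\[
f_k(u)=\vol\{w\in A_k:d_+(w\cdot g_k,u)\le2e^{q'}\}/\vol V[q'].
\]
Then $f_k\ll1$ by the bi-Lipschitz property, $f_k$ is supported in $V[t+1]$, and $\int f_k\ge\vol A_k\gg p\vol V[t]$. By Cauchy--Schwarz, $\int f_kf_{k'}\gg p^2\vol V[t]$ for some $k\ne k'$. Order the pair so that $g=g_kg_{k'}^{-1}$ has $\dev_{t_{j+1}}(g)>r_j+1$. Note that $y_k=gy_{k'}$.

The pairs $(w,w')\in A_k\times A_{k'}$ with $d_+(w\cdot g,w')\le8e^{q'}$ have measure $\gg p^2\vol V[t]\vol V[q']$. Write $w\cdot g=\varsigma(z(w\cdot g))\tilde w$. We obtain a set $A'\subset A_k$, of proportion $\gg p^2$ in $V[t]$, with
\[
\den_V(F;\tilde wy_{k'},q'+3)\gg p^2\qquad(w\in A').
\]
Let $P$ be the polynomial \eqref{eq:rational} for $g$, and $\xi=\varsigma\circ P$. Since $wy_k=b\,(w\cdot g)y_{k'}$, the point $\tilde wy_{k'}$ is within $\beta^{1/4}$ of $\xi(w)^{-1}wy_k$. Moreover $P$ and $\xi$ vary by at most $e^{O(q)+\tau-t}\le\sqrt\beta$ on each ball $V[\tau]w$.

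By \eqref{eq:cover}, for half of the $w\in A'$ the set $A'$ has density $\gg p^2$ in $V[\tau]w$. For such $w$, the definition of $\cN_{i+1}$ shows that $(A'\cap V[\tau]w)y_k$ meets at least $\delta^{\eps_1}\cN_i$ of the $\cN_i$ cells of $F$. So a single cell is met for all $w$ in a set $A''$ of proportion at least $\delta^{2\eps_1}$ in $V[t]$. With $x$ a point of that cell,
\begin{equation}\label{eq:inv}
\den_V\bigl(B_{e^{-q}}E;\ \xi(w)^{-1}x,\ q'+3\bigr)\gg p^2\qquad(w\in A'').
\end{equation}

\smallskip
\emph{Step 4: a larger group.}
We have $d_+(1\cdot g,V)\le r_j$, while $d_+(w\cdot g,V)>r_j+1$ somewhere on $V[t-q]$. So $P(1)$ is bounded and $P$ has oscillation $\gg1$ on $V[t-q]$. As $\log V[t-q]\subset O(e^{-q})\Pi_t$, it follows that $\|P\|\gg e^q$ somewhere on $\exp\Pi_t$.

For $u\in V[0]$, \eqref{eq:cocycle} and \eqref{eq:rational} give
\[
z(u\xi(w))=P(uw)+O(\beta^{1/4})=P(w)+O(\beta^{1/4}).
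\]
Hence $z(\xi(w)^{-1}u\xi(w))=O(\beta^{1/5})$. Differentiating this polynomial at $u=1$ shows that $\Ad(\xi(w))^{-1}$ maps unit vectors of $\kv$ to within $O(\beta^{1/5})$ of $\kv$.

Regard $\xi$ as a polynomial map on the cube; its coefficients are at most $e^{O(q)}$. Consider pairs consisting of a group in $\mathscr U$ of dimension $\dim V$, recorded by the orthogonal projector onto its Lie algebra, and a polynomial map of the given degree into its normaliser in $U^+$. They form a real algebraic set. By \eqref{eq:loj}, we can move $V$ and $\xi$ by at most $\beta^c$ so that $\xi$ normalises $V$ exactly. Then \eqref{eq:inv} persists with $2e^{-q}$ and $q'+4$.

Let $\bar\xi$ be the image of $\xi$ in the normaliser modulo $V$. We identify the Lie algebra of this quotient with a subspace of $\kv^\perp$. The logarithmic partial derivatives $\bar\xi^{-1}\partial_k\bar\xi$ are polynomials on the cube. Let $Z$ be the one with the largest supremum $\Upsilon$, say for $k=1$. Since $\log\bar\xi$ is bounded at the centre and at least $e^{cq}$ somewhere, and the group is nilpotent, $\Upsilon\ge e^{cq}$. By Lemma \ref{lem:poly}(2), after removing measure $\delta$ we have $\|Z\|\ge\delta^C\Upsilon$ on $A''$.

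Put $\varepsilon=\Upsilon^{c_0-1}$ with $c_0>0$ small in terms of $n$. Choose $w\in A''$ such that $A''$ has density $\gg\delta^{2\eps_1}$ in the segment $w+[-\varepsilon,\varepsilon]e_1$. Let $V'\in\mathscr U$ have Lie algebra $\kv+\R Z(w)$. Since $Z$ is $O(\Upsilon)$-Lipschitz, integrating the logarithmic derivative gives
\[
\xi(w+re_1)^{-1}\xi(w)\in b_r\exp(-rZ(w))V\qquad(|r|\le\varepsilon),
\]
where $b_r\in U^+$ normalises $V$ and $\dist(b_r,1)\ll\varepsilon^2\Upsilon(\varepsilon\Upsilon)^{O(1)}\le\Upsilon^{-1/2}$. Conjugation by $b_r$ preserves the Haar measure of $V$ and changes $|\cdot|$ by $O(1)$, so we may move $b_r$ to the left in \eqref{eq:inv}. Put $x'=\xi(w)^{-1}x$. It follows that
\[
\mathcal S=\{v'\in\exp([-\varepsilon,\varepsilon]Z(w))V:\ |v'|\le Ce^{q'},\ v'x'\in B_{e^{-cq}}E\}
\]
has Haar measure $\gg\delta^{3\eps_1}\,\varepsilon\|Z(w)\|\vol V[q']$ in $V'$.

Since $\varepsilon\|Z(w)\|\ge e^{cq}$ and $q$ is large compared with $t_*$, the set $V'[t_*]\mathcal S$ has measure $\ll\varepsilon\|Z(w)\|\vol V[q']$. Covering $\mathcal S$ as in \eqref{eq:cover}, we find $y'\in\mathcal Sx'$ with
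\[
\den_{V'}(B_{\delta/2}E;y',t_*)\gg\delta^{3\eps_1}.
\]
As $y'$ is within $e^{-cq}$ of $E$, \eqref{eq:dioph} gives $\Delta_{l_0}(y',t_*)\ge\delta^{-A_0}$. This contradicts the inductive hypothesis, because $3\eps_1<\eta_0$. \qed

\appendix
\section{Flattening}\label{sec:flat}

We prove Proposition \ref{prop:flat}. For related results on abelian convolutions see Khalil \cite{Kha} and Algom--Khalil \cite{AK}. The use of a central limit estimate at each scale follows Hochman \cite{Hoc}, and the passage from sumsets to $L^2$ norms follows Bourgain and Gamburd \cite{BG}.

\begin{lemma}\label{lem:sumset}
For every $\eps>0$ there are $k,\eta>0$ such that for small $\rho$ the following holds. If $K'\subset K$ and $\sigma(K')\ge\rho^\eta$, then at least $\rho^{\eps-m}$ balls of radius $\rho$ are needed to cover the $k$-fold sumset of $K'$.
\end{lemma}

\begin{proof}
Let $\PP'$ be $\PP$ conditioned on $s(\omega)\in K'$. By non-degeneracy there is $q$ such that for every linear map $L$ two of the sets $LK_v$, $|v|=q$, are at distance $\gg\|L\|$. Call $w$ \emph{fair} if $\PP'(wv\mid w)\ge\PP(v)/2$ for all $|v|=q$. The relative entropy of $\PP'$ with respect to $\PP$ is at most $\eta|\log\rho|$. By the chain rule and Pinsker's inequality, the $\PP'$-expected number of unfair prefixes is $O(\eta|\log\rho|)$.

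Fix a large integer $M$; implied constants will not depend on $M$ or $k$. Let $Z$ be the sum of $k$ independent copies of $s(\omega)$ under $\PP'$. For a positive definite $\Sigma$, let $G_\Sigma$ be an independent centred Gaussian with covariance $\Sigma$, and let $h(\Sigma)$ be the differential entropy of $Z+G_\Sigma$. Write $|x|_\Sigma=\|\Sigma^{-1/2}x\|$. Let $w_\Sigma$ be the shortest prefix with $\|\Sigma^{-1/2}M_w\|\le1$. Unless $\Sigma\ge I$, it is nonempty and this norm is $\gg1$. Starting from $\rho^2I$, we increase $\Sigma$ as follows until $\Sigma\ge I$.

(a) If $w_\Sigma$ is unfair with probability at least $\frac12$, replace $\Sigma$ by $C\Sigma$, with $C$ so large that every $w_\Sigma$ becomes strictly shorter. This increases $h$ by $O(1)$.

(b) Otherwise take two samples $s,s'$ that are conditionally independent given $w_\Sigma$. With probability $\gg1$ we have $|s-s'|_\Sigma\asymp1$. So there is $e\in K-K$ with $|e|_\Sigma\asymp1$ such that $|s-s'-e|_\Sigma\le M^{-2}$ with probability $\gg M^{-2m}$. Replace $\Sigma$ by $\Sigma'=\Sigma+M^2ee^{\mathsf T}$.

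Step (b) also increases $h$ by $O(1)$. To see this, sample each summand of $Z$ by drawing the unordered pair $\{s,s'\}$ and then tossing a coin. If $k$ is large in terms of $M$, then with probability at least $1-1/M$ there are $M^2$ pairs whose difference is within $M^{-2}$ of $\pm e$. Let $\cF$ record all pairs and all coins except the coins of these $M^2$ pairs. With $\mathsf g$ a standard normal variable independent of everything, and $\mathrm I$ denoting mutual information,
\[
h(\Sigma')-h(\Sigma)=\mathrm I(\mathsf g;Z+G_\Sigma+M\mathsf ge)\le\mathrm I(\mathsf g;Z+G_\Sigma+M\mathsf ge\mid\cF).
\]
On the likely event, given $\cF$, the variable $Z$ is a constant plus $e/2$ times a sum of $M^2$ random signs, up to an error of $\Sigma$-norm at most $1$. So $Z+G_\Sigma$ has density $\ll M^{-1}\det\Sigma^{-1/2}$, while $Z+G_\Sigma+M\mathsf ge$ has covariance $\ll\Sigma'$. The conditional information is then $O(1)$. On the unlikely event it is $O(\log M)$. This proves the assertion.

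The prefixes $w_\Sigma$ at different steps (a) are different, so there are $n_a\ll\eta|\log\rho|$ such steps. After $n_b$ steps (b) we have $\det\Sigma\ge\rho^{2m}M^{n_b}$ and $\|\Sigma\|\ll C^{n_a}(1+M^2n_b)$. Hence $n_b\ll|\log\rho|/\log M$ for small $\rho$. The process therefore stops, and then $h(\Sigma)\ge0$. So
\[
h(\rho^2I)\ge-O(\eta+1/\log M)|\log\rho|.
\]
If $\cN$ balls of radius $\rho$ cover the sumset, then $h(\rho^2I)\le\log(\cN\rho^m)+O(1)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Fix $\eps'\in(0,\frac14)$. Let $\sigma_\rho$ be the law of $s$ rounded to $\rho\Z^m$, let $\check\sigma_\rho$ be its reflection, and put $\mu_j=(\sigma_\rho*\check\sigma_\rho)^{*2^j}$. For large $J$ and small $\rho$, some $j<J$ satisfies $\|\mu_j*\mu_j\|_2\ge\rho^{m/J}\|\mu_j\|_2$.

We use the weighted Balog--Szemer\'edi--Gowers lemma \cite[Section 1.4]{Tao}. It says that if a symmetric finitely supported probability measure $\mu$ has $\|\mu*\mu\|_2\ge\|\mu\|_2/Q$ with $Q\ge2$, then there is a $Q^{O(1)}$-approximate subgroup $\mathcal H$ with $|\mathcal H|\le Q^{O(1)}\|\mu\|_2^{-2}$, some translate of which has $\mu$-mass at least $Q^{-O(1)}$. In our case some translate of $\mathcal H$ then has $\sigma_\rho$-mass at least $\rho^{O(1/J)}$. Lemma \ref{lem:sumset} with $\eps'/2$ gives
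\[
\rho^{\eps'/2-m}\ll|k\mathcal H|\le\rho^{-O(k/J)}\|\mu_j\|_2^{-2}.
\]
For $J$ large this yields $\|\mu_J\|_\infty\le\|\mu_j\|_2^2\le\rho^{m-\eps'}$. So the product $(x,c)\in\mathbf N_m$ of $2^J$ pairs $s_{2i}^{-1}s_{2i-1}$ has the following property: $x$ lies in any given ball of any radius $\rho\le1$ with probability $O(\rho^{m-\eps'})$.

Let $\mathbf n$ be the product of $2r$ independent such blocks $(x_i,c_i)$, and let $\hat\mu(\theta,\varpi)$ be the Fourier transform of its law, with $\varpi$ an alternating form. The second coordinate of $\mathbf n$ is $\sum c_i+\frac12\sum_{i<j}x_i\wedge x_j$. Collect the odd and even $x_i$ into independent vectors $\mathbf x,\mathbf y\in\R^{mr}$. Then
\[
|\hat\mu(\theta,\varpi)|^2\le\mathbb E_{\mathbf y}\bigl|\mathbb E_{\mathbf x}F(\mathbf x)e^{i\langle B\mathbf x,\mathbf y\rangle}\bigr|^2,\qquad|F|\le1.
\]
Here $B$ is the tensor product of $\varpi/2$ with the invertible $r\times r$ matrix having $1$ on and above the diagonal and $-1$ below. So $B$ has at least $r$ singular values $\gg\|\varpi\|$.

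Let $\|\varpi\|\ge1$. The inner expectation is a function of $\mathbf y$ with spectrum in a ball of radius $O(\|\varpi\|)$. At the cost of a factor $O(\|\varpi\|^{\eps'r})$ we may therefore replace the law of $\mathbf y$ by a fixed Schwartz weight with compact spectrum. Expanding the square, with $\mathbf x'$ an independent copy of $\mathbf x$, we get
\[
|\hat\mu(\theta,\varpi)|^2\ll\|\varpi\|^{\eps'r}\,\PP\bigl(\|B(\mathbf x-\mathbf x')\|\ll1\bigr)\ll\|\varpi\|^{(2\eps'-1)r}\le\|\varpi\|^{-r/2}.
\]
For $r$ large, the frequencies with $\|\varpi\|\ge\rho^{-\eps'}$ thus contribute $O(1)$ to the integral of $|\hat\mu|^2$ over the ball of radius $1/\rho$. For each remaining $\varpi$, Plancherel's theorem in $\theta$ and the bound on the first coordinate give $\int_{\|\theta\|\le1/\rho}|\hat\mu|^2\dd\theta\ll\rho^{-\eps'}$. The whole integral is therefore $O(\rho^{-(1+m^2)\eps'})$. Equivalently, summing over a grid of cubes $\mathcal Q$ of side $\rho$,
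\[
\sum_{\mathcal Q}\PP(\mathbf n\in\mathcal Q)^2\ll\rho^{\dim\mathbf N_m-(1+m^2)\eps'}.
\]
The proposition follows by Cauchy--Schwarz, with $\eps'$ small in terms of $\eps$.
\end{proof}

\end{document}
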